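# Packing the larger half of the trees in the tree packing conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** The tree packing conjecture of Gyárfás says that any trees $T_1,\dots,T_n$ with $|T_t|=t$ pack into $K_n$. We prove that the largest $(\frac12-o(1))n$ of them always pack into $K_n$. This was previously known for the largest $cn$ trees, with a small unspecified $c>0$. We also prove that all $n$ trees pack into $K_{(1+o(1))n}$. Neither result places any restriction on the trees.

## 1. Introduction

Graphs *pack* into $K_n$ if $K_n$ contains edge-disjoint copies of them. Throughout, $T_t$ is a tree with $t$ vertices. Gyárfás (see [9]) conjectured that any $T_1,\dots,T_n$ pack into $K_n$. The best previous results are as follows.

* **The largest trees.** Hobbs, Bourgeois and Kasiraj [11] packed the largest three. Balogh and Palmer [2] packed the largest $n^{1/4}/10$ if none is a star. For fixed $k$ and large $n$, Żak [16] packed the largest $k$ if each has enough leaves or a long enough pendant path, and hence the largest five unconditionally. Janzer and Montgomery [12] proved that the largest $cn$ trees always pack, for a small unspecified $c>0$. This settled a conjecture of Bollobás.
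* **The smallest trees.** Bollobás [3] packed the smallest $\lfloor n/\sqrt2\rfloor$. He noted that the Erdős–Sós conjecture, now a theorem (see [14]), gives $\lfloor\sqrt3n/2\rfloor$.
* **Restricted degrees.** Following [4, 8, 13], Allen, Böttcher, Clemens, Hladký, Piguet and Taraz [1] proved the conjecture for large $n$ and maximum degree at most $cn/\log n$. An approximate version without a degree bound is raised as a problem in [12].

The preprint [5] announces a proof of the whole conjecture. Later work [6] still treats it as a conjecture, and we do not use [5].

Our results are the following. In each, $\varepsilon>0$ is arbitrary and $n\ge n_0(\varepsilon)$.

**Theorem 1.** *Any trees $T_t$, $(\frac12+\varepsilon)n\le t\le n$, pack into $K_n$.*

**Theorem 2.** *Any trees $T_1,\dots,T_n$ pack into $K_{\lfloor(1+\varepsilon)n\rfloor}$.*

Theorem 1 raises the constant in [12] to $\frac12-o(1)$, so the packed trees cover $\frac34-o(1)$ of the edges of $K_n$. Theorem 2 is the approximate conjecture for arbitrary trees; equivalently, the smallest $(1-o(1))n$ trees pack into $K_n$. Both follow from one statement.

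**Theorem 3.** *Suppose that at least $\varepsilon n$ of the trees $T_t$ with $(\frac12+\varepsilon)n\le t\le n$ satisfy $\Delta(T_t)\le t-\varepsilon n$. Then the trees $T_t$, $\varepsilon n\le t\le n$, pack into $K_n$.*

In all three theorems we may assume that $\varepsilon$ is small.

*Proof of Theorems 1 and 2 from Theorem 3.* For Theorem 1, add paths of all smaller orders and apply Theorem 3 with $\varepsilon/3$.

For Theorem 2, add paths of orders $n+1,\dots,n'$, where $n'=\lfloor(1+\varepsilon/2)n\rfloor$. Theorem 3 with $\varepsilon/10$ packs all trees of order at least $s=\lceil\varepsilon n'/10\rceil$ into $K_{n'}$. The others pack greedily into a disjoint $K_{3s}$, whose unused edges always contain a subgraph of minimum degree at least $s$. ∎

The ordering of star centres below follows [12]. The use of a specially reserved vertex to finish a random embedding goes back to [10] and is also used in [12]. Section 6 is a weighted version of the Zaks–Liu packing of stars and paths [17].

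## 2. Tools and set-up

Choose constants
$$1/n\ll1/K\ll\xi\ll\tau\ll\kappa\ll\rho\ll\gamma\ll\zeta\ll\delta\ll\theta\ll\eta\ll\beta\ll\varepsilon .$$
We omit roundings that do not matter. "Whp" means with probability $1-\exp(-n^{\Omega(1)})$. The image of a tree vertex is its *host*. In a *top-down* order, every vertex comes after its ancestors.

We use the Azuma–Hoeffding inequality and its standard bounded-differences forms for independent variables and random permutations. In particular, let $\chi_i$ be indicators with $\mathbb P(\chi_i=1\mid\text{past})\le\pi$, and let $0\le a_i\le a$ with $\sum a_i=D$. The Chebyshev and Azuma inequalities for the associated martingale give
$$\mathbb P\Big(\sum a_i\chi_i\ge\pi D+s\Big)\le\min\big\{\pi aD/s^2,\ e^{-s^2/(2aD)}\big\}.\tag{1}$$

We also use two published theorems.

**Theorem A** (Sauer–Spencer [15]). *Two $m$-vertex graphs whose maximum degrees satisfy $2\Delta_1\Delta_2<m$ pack into $K_m$.*

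**Theorem B** (Ehard–Glock–Joos [7, Theorem 1.2]). *Let $a\in(0,1)$, $r\ge2$, $b=a/(50r^2)$, and let $\Delta$ be sufficiently large. Let $\mathcal H$ be an $r$-uniform hypergraph with degrees at most $\Delta$, codegrees at most $\Delta^{1-a}$ and at most $\exp(\Delta^{b^2})$ edges. Take at most $\exp(\Delta^{b^2})$ functions $\omega:E(\mathcal H)\to\mathbb R_{\ge0}$, each with $\omega(E(\mathcal H))\ge\Delta^{1+a}\max\omega$. Then some matching $\mathcal M$ satisfies $\omega(\mathcal M)=(1\pm\Delta^{-b})\,\omega(E(\mathcal H))/\Delta$ for all of them.*

**Classes of trees.** Call $T$ *far* if $\Delta(T)\le|T|-\eta n$. Put $k=\delta n$, and let $S_0,\dots,S_{k-1}$ be the $k$ largest far trees, in decreasing order. Let $M=|S_{k-1}|-1$. By hypothesis, $M+1\ge(\frac12+\varepsilon)n$. The other trees of order greater than $M$ are *near-stars*. The trees of order between $\varepsilon n$ and $M$ are *main* trees.

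Let $V(K_n)=[n]$, $V=[M+k]$ and $W=[n]\setminus V$. The $i$-th largest near-star will have its vertex of maximum degree at $n-i+1\in W$. For $w\in W$, let $g(w)$ be the number of trees $S_j$ larger than the near-star of $w$. This near-star has $w-1-g(w)$ edges, while $w$ has $w-1$ *down-edges*, that is, edges to smaller vertices.

The set $W_j=\{w:g(w)>j\}$ is an initial segment of $W$, and
$$|V\cup W_j|=|S_j|+j,\qquad |W_j|\le|S_j|/2-\varepsilon n.\tag{2}$$
By averaging, choose $k_0\in[\kappa n,2\kappa n]$ such that
$$|\{w:k_0<g(w)\le k_0+\tau n\}|\le2\tau n/\kappa.\tag{3}$$
We call $S_j$ *early* if $j<k_0$, and a *booster* otherwise.

**Plan.** We embed the early trees one at a time, each at a net cost of at most one edge to each vertex of $W_j$ (Sections 3 and 4). We then embed most of the boosters and main trees by rounding a fractional packing (Sections 5 and 6). Boosters cost slightly less than one edge per vertex, and this saving makes room for the main trees. Section 7 completes these embeddings and adds the near-stars.

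## 3. Cores and absorption

Write $\operatorname{lf}(T)$ for the number of leaves of $T$. For a subtree $C$, let $\partial C$ be the set of its vertices with a neighbour outside $C$.

**Lemma 4.** *Each $T=S_j$ can be rooted so that there are a subtree $C$ containing the root, disjoint sets $R,I,J\subseteq V(C)$, and vertices $u_0,u_1,u_2\in R$ with $u_1\ne u_2$, satisfying the following.*

* **(C1)** *$|C|\le10\eta n$, $\partial C\subseteq R$ and $|R|\le2/\eta$.*
* **(C2)** *For every $v\in V(T)$, at least $\eta^2n/3$ vertices of $C^\circ:=V(C)\setminus(R\cup I\cup J)$ lie outside $N[v]$.*
* **(C3)** *$J$ consists of $\lceil\eta^5\operatorname{lf}(T)\rceil$ leaves, with parents in $R\cup C^\circ$. The vertex $u_0$ has the most children in $J$.*
* **(C4)** *$I$ is an independent set of non-root vertices of degree at most $2$, and $\eta^4n\le|I|\le2\eta^4n$. No vertex is the parent of more than half of $I$. The vertices $u_1,u_2$ have the most and second most children in $I$, and no other vertex of $R$ has any.*

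*Proof.* Let $s=\eta n$. By repeatedly cutting off a union of branches at one vertex, split $T$ into at most $1/\eta$ edge-disjoint subtrees (*chunks*) with between $s$ and $3s$ edges. Fewer than $1/\eta$ vertices lie in more than one chunk. Let $C_1$ be a chunk with at least $\eta\operatorname{lf}(T)$ leaves of $T$, and let $v$ have maximum degree in $C_1$.

If $d_{C_1}(v)\le s/2$, put $C=C_1$. Otherwise, suppose first that some chunk misses $v$. Then some chunk $C_3$ missing $v$ meets a chunk $C_2$ containing $v$, and we put $C=C_1\cup C_2\cup C_3$. If all chunks contain $v$, then, as $T$ is far, some chunk $C_2$ has at least $\eta(\eta n-1)$ edges missing $v$, and we put $C=C_1\cup C_2$.

In every case, each $u\in V(C)$ is missed by at least $\eta^2n/2$ edges of $C$. So at least $\eta^2n/2$ vertices of $C$ lie outside $N[u]$. Rooting $C$ at $u$ shows that at least half of them have degree at most $2$ in $C$.

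Root $T$ at a non-leaf of $C$, and choose $J$ and $u_0$. Call a non-root vertex of $C$ *eligible* if it has degree at most $2$, is not in $\partial C\cup J$, and has no child in $J$. If two vertices each have at least $\eta^4n$ eligible children, call them $u_1,u_2$. Let $I$ consist of $\eta^4n/2$ eligible children of each, other than $u_1,u_2$.

Otherwise, let $u$ have the most eligible children. At least $\eta^2n/5$ eligible vertices lie outside $N[u]$, and at most $2\eta^3n$ of them are children of $\partial C\cup\{u_0\}$. Choose an independent set $I$ of size $2\eta^4n$ among the rest, and then choose $u_1,u_2$.

Finally put $R=\partial C\cup\{u_0,u_1,u_2\}$. ∎

We call the vertices of $I$ *items*. All their neighbours lie in $R\cup C^\circ$.

**Private hosts and reserved edges.** Fix disjoint sets $B_0,H\subseteq V$ with $|B_0|=\beta n$ and $|H|=\theta n$. Split $H$ into *blocks* of size $m=\lceil n^{0.05}\rceil$. Give each $S_j$ a *home block*, with at most $\theta^3m$ trees per block. Give each vertex of its set $R$ its own *private host* in that block. Let $y_1^j,y_2^j$ be the private hosts of $u_1,u_2$.

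Split the vertices of $V$ other than the $y_a^j$ into sets $V_1,V_2$, each containing half of $B_0$. *Reserve* for $S_j$ all edges from $y_a^j$ to $V_a$, for $a=1,2$. For $i<j$, reserve $y_1^iy_1^j$ and $y_2^iy_2^j$ for $S_i$, and reserve $y_1^iy_2^j$ and $y_2^iy_1^j$ for $S_j$. Thus every other vertex of $V$ is joined to $y_1^j$ or $y_2^j$ by an edge reserved for $S_j$.

An edge is *blocked* for $S_j$ if it is used by another tree or is reserved for some $S_i$ with $i>j$.

**Lemma 5.** *Let $B_0\cup H\subseteq U\subseteq V$. Suppose that $S_0,\dots,S_{j-1}$ are embedded, other trees are possibly partly embedded, and the following hold.*

* **(A1)** *Only trees $S_i$ use edges inside $U$. No such edge reserved for $S_i$, $i\ge j$, is used by another tree. A private host of one $S_i$ is used by the others only for items. For $i<j$, the set $C^\circ$ of $S_i$ is embedded in $B_0$.*
* **(A2)** *For each $x\in U$, after disregarding at most one $S_i$ with $i<j$, at most $8\theta n$ edges from $x$ to $B_0$ are used.*
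* **(A3)** *$S_j$ uses no vertex of $B_0$ yet. A set $B'\subseteq B_0$ of size at least $(\beta-\theta)n$ is given, each vertex of which lies on at most $\theta n$ used edges inside $U$.*

*Put the set $R$ of $S_j$ on its private hosts. Embed $C^\circ$ top-down, each time choosing uniformly an unused vertex of $B'$ that creates no blocked edge. Then every step has at least $\beta n/2$ choices. With probability at least $0.9$, the items can then be embedded onto any set of $|I|$ vertices of $U$ unused by $S_j$, without blocked edges.*

*Proof.* Each vertex of $B'$ and each host of $R$ lies on at most $2\theta n$ blocked edges inside $U$. No edge between hosts of $R$ is blocked. A vertex being embedded has at most $|R|+1$ embedded neighbours, which gives the bound on the number of choices.

Every $x\in U$ has at least $\eta^3n$ unblocked edges to $B_0$. Indeed, if $x=y_a^i$ with $i>j$, then half of these edges are unreserved and at most $8\theta n+2$ are used. Otherwise none is reserved for a later tree, and the claim follows from (A2) and (C2).

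Fix $\eta^3n$ such neighbours of $x$. Each step takes one with probability at most $2\eta^3/\beta$, so whp at most half are ever taken. We stop all martingales for $x$ if this fails. Until then, each step chooses a vertex unblocked to $x$ with probability at least $f:=\eta^3$. It chooses a vertex blocked to $x$ with probability at most $\pi_x:=2b(x)/(\beta n)$, where $b(x)$ counts the blocked edges from $x$ to $B'$. Note that $\sum_{x\in U}\pi_x\le4\theta n$.

An item *half-fits* $x$ if its parent's host is unblocked to $x$. It *fits* $x$ if this holds for all its neighbours. Distinct items have distinct children, and a child outside $R$ is embedded after the item's parent. So by Azuma's inequality, whp every $x$ that is half-fitted by $h\ge\sqrt n$ items is fitted by at least $fh/3$.

Let $d$ be the number of items with parent $u_2$, and $D$ the number with parent outside $\{u_1,u_2\}$. Then $d+D\ge|I|/2$. By the reserved edges, every unused $x$ is half-fitted by at least $d$ items. Call an unused $x$ *exceptional* if fewer than $f|I|/8$ items half-fit it.

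If $d\ge|I|/4$, no vertex is exceptional. Otherwise $D\ge|I|/4$, and we apply (1) with $a=d$, $\pi=\min\{\pi_x,1-f\}$ and $s=fD/2$. If $d<\sqrt n$, then whp no vertex is exceptional. If $d\ge\sqrt n$, the expected number of exceptional vertices is at most $16\theta nd/(f^2D)+o(1)$. So with probability at least $0.95$ there are at most $fd/3$ of them, and each is fitted by at least $fd/3$ items.

Now check Hall's condition for a set $X$ of at most $|I|$ unused vertices. If $|X|>4\theta n$, every item fits some vertex of $X$. If $X$ contains a non-exceptional vertex, at least $f^2|I|/24>4\theta n$ items fit that vertex. If all of $X$ is exceptional, the previous paragraph applies. ∎

## 4. The early trees

Before $S_j$ is embedded, the used edges inside $W$ will form a $(j+1)$-colourable graph. Each colour class spans a clique of unused edges. The next lemma cuts $S_j$ to fit these cliques. It is the source of the constant $\frac12$.

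**Lemma 6.** *Let $C$ be a subtree containing the root of a tree $T$. Let $n_0,\dots,n_j\ge0$ satisfy $|T|-|C|\ge2\sum n_i+2(j+1)$. Then there are disjoint sets $X_i\subseteq V(T)\setminus V(C)$ with $|X_i|=n_i$, and at most $j$ vertices of $\bigcup X_i$ called ghosts, with the following property. Every non-ghost in $X_i$ has all its children in $X_i$, and at most one of them is a ghost.*

*Proof.* We mark and remove vertices in steps, one step for each $n_i>0$. A vertex is *active* if it is outside $C$, is not removed, and is not a marked vertex with a marked parent.

In the step for $n_i$, take a deepest vertex $u$ with at least $n_i$ active proper descendants. The subtree of each child of $u$ has at most $n_i$ active vertices. So some union of these subtrees has between $n_i$ and $2n_i$ active vertices. Let $X_i$ be the $n_i$ deepest of them, and declare its marked vertices ghosts. Remove the chosen subtrees and mark $u$. Then, while some unmarked vertex has two marked children, mark it.

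A vertex that is neither marked nor removed has no removed child and at most one marked child. This gives the stated property of $X_i$.

Let $\Phi$ count the ghosts together with the unremoved marked vertices that have no marked parent. Choosing $X_i$ and removing the subtrees does not increase $\Phi$. Marking $u$ increases it by at most one, and each further marking decreases it. Hence at most $2(j+1)$ vertices are ever marked, so enough active vertices always remain. Also $\Phi\le j$ before the last step, so there are at most $j$ ghosts. ∎

**Proposition 7.** *We can embed the early trees edge-disjointly and set aside further edges inside $W$, each as a gift to its lower end, so that the graph $F_0$ of all these edges satisfies the following.*

* **(E1)** *Each $w\in W$ has at most $k_0$ lower neighbours in $W$ and at most $2k_0$ neighbours in $V$.*
* **(E2)** *The number of down-edges of $w$ in $F_0$, minus the number of gifts to $w$, is at most $\min\{g(w),k_0\}$.*
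* **(E3)** *(A1) holds for $U=V$ and $j=k_0$. Each set $R$ is on its private hosts. Every other non-item placed in $V$ was put on a vertex outside $H$ that then lay on at most $\rho n$ used edges.*

*Proof.* Gifts count as used and blocked. Suppose that the statement holds with $j$ in place of $k_0$. We embed $T=S_j$.

Call a vertex of $V$ *light* if it lies on at most $\rho n$ used edges. At most $2k_0/\rho\le\rho n$ vertices of $V$ are not light. Condition (A2) follows from (E3), by disregarding the last tree that put a non-item on $x$. So Lemma 5 applies with $U=V$ and with $B'$ the set of light vertices of $B_0$. The private hosts of $T$ have no blocked edges to $W$.

*Step 1: fill $W_j$.* By (E1), greedy colouring splits $W_j$ into $j+1$ classes spanning no used edge. By (2), Lemma 6 applies to their sizes. Assign $X_i$, in top-down order, to the vertices of the $i$-th class in increasing order. Put each non-ghost at its position, and leave the positions of ghosts vacant.

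Let $W^*$ be the set of positions of non-ghosts that have a sibling. Then $|W^*|\le2\operatorname{lf}(T)$.

*Step 2: embed $R\cup C^\circ$* randomly as in Lemma 5. Let $d_0$ be the number of children of $u_0$ in $J$. Call $w\in W^*$ *weak* if more than half of the leaves in $J$ have their parent's host blocked to $w$.

Each random step is blocked to $w$ with probability at most $8\kappa/\beta$. By (1), the expected number of weak vertices is at most $|W^*|\cdot128\kappa d_0/(\beta|J|)\le d_0/10$. So with probability at least $0.9$ there are at most $d_0$.

*Step 3: embed the remaining vertices outside $C$*, including the ghosts, top-down. Put each such vertex $u$ on a uniformly random unused light vertex of $V\setminus H$ that is unblocked to its parent's host. If $u$ has exactly one child and that child is in $W$, require the same for the child's host. Then *evict* from $W$ every child of $u$ whose edge to $u$ is blocked. Evicted vertices are embedded later in this step.

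Let $E\subseteq W^*$ be the set of positions vacated by eviction, and abort if $|E|>|J|/2$. By (2), at most $|V|+|E|$ vertices of $T$ are not in $W$. These include $I\cup J$, which is not yet embedded. So at least $|I|$ vertices of $V$ are unused, and each step has at least $\eta^4n/2$ choices.

A given position is therefore vacated with probability at most $8\kappa/\eta^4$. By Markov's inequality, we abort with probability at most $0.1$. Fix an outcome in which we do not abort, at most $d_0$ vertices are weak, and the conclusion of Lemma 5 holds.

*Step 4: finish.* Cover the weak vertices of $E$ with children of $u_0$ in $J$. Cover the rest of $E$ greedily with leaves from $J$. Put the remaining leaves of $J$ on light vertices of $V\setminus H$, as in Step 3. At least $|I|$ vertices of $V$ remain unused, so Lemma 5 embeds the items.

Whenever a vertex at $w\in W$ has a ghost child, give $w$ the edge to that ghost's vacant position. This position is higher and in the same colour class, so the edge is unused.

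Each $w\in W_j$ has now lost at most one down-edge, or has lost two and received a gift. At most one of the lost edges lies inside $W$. Vertices of $W\setminus W_j$ lose none. This completes the induction. ∎

## 5. Rounding a fractional packing

In this section, implicit constants may depend on all parameters except $n$.

### Hubs and petals

Given a rooted tree and a bounded set of prescribed vertices, we can choose at most $n/K$ *hubs*, including these vertices and the root, such that every component left by deleting the hubs has at most $4K$ vertices and at most two neighbouring hubs. To see this, repeatedly select a deepest vertex whose subtree has more than $4K$ vertices, and delete that subtree. Then add the prescribed vertices, the root, and the branch vertices of the subtree spanned by everything selected.

The components are called *petals*. The hub above a petal is its *owner*, and the petal vertex adjacent to the owner is its *root*. A hub below a petal is its *second hub*. Each hub is the second hub of at most one petal.

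For a main tree we prescribe any $1/\gamma$ vertices. For a booster we prescribe $\partial C$, and then ignore all hubs and petals inside $C-\partial C$. Let $p_T$ be the number of petals of $T$, and let $v_T$ and $e_T$ be their total numbers of vertices and edges. Then $p_T+e_T=v_T$.

The *skeleton* of $T$ is the forest on its hubs in which two hubs are joined if they are adjacent in $T$ or adjacent to a common petal. The *weight* of a hub is the number of petals it owns plus $\sqrt K$ times its skeleton degree. The total weight is at most $p_T+2n/\sqrt K$.

In each skeleton, at most $1/\gamma$ hubs will be designated *principal*. Take these and all hubs of weight at least $n^{0.99}$, and add the branch vertices of the subforest they span. Call the resulting hubs *big* and the others *small*. There are at most $5n^{0.01}$ big hubs, and each small hub has at most two big neighbours in the skeleton.

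We will partition $[n]$ into blocks of size at most $m$, each the home of at most $m$ trees. An embedding of the hubs is *good* if:

* **(H1)** The skeletons are embedded edge-disjointly and avoid $F_0$. Each host carries weight at most $3n$, and hence at most $3n/\sqrt K$ skeleton edges.
* **(H2)** Big hubs lie in their tree's home block, and small hubs lie outside it. Small hubs adjacent in the skeleton lie in different blocks.
* **(H3)** For any blocks $Y,Y'$, the small hubs in $Y'$ of trees with home $Y$ have total weight at most $2n^{0.99}$.

**Lemma 8.** *Let $\gamma\le\sigma\le\theta$ and $\Omega\le2n$. Let $Q$ be a union of blocks of size $m$, with $|Q|\ge\tau n/2$. Suppose that each block is home to at most $m$ skeletons, of total weight at most $\Omega m$, and has at most $\sigma m$ vertices declared closed.*

*Suppose that the principal hubs include all hubs of weight above $\sigma n$. Suppose that they are already embedded in their home blocks consistently with (H1), with at most $1/\gamma$ on each host. Suppose also that every vertex of $Q$ that is not closed, or that carries a hub, has at most $3\rho m$ non-closed $F_0$-neighbours in each block.*

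*Then this extends to a good embedding in $Q$. Closed vertices receive no further hubs, and any vertex that does receive one has final weight at most $\Omega+6\sigma n$.*

*Proof.* Embed all remaining big hubs, and then all small hubs, each tree top-down. Always choose a host of least current weight among those not forbidden. We forbid closed vertices, vertices used by the same tree, and vertices joined to the host of an embedded neighbour by an edge of $F_0$ or a skeleton edge.

A big hub is placed in its home block and has at most $1/\gamma+1$ embedded neighbours. Here we also forbid hosts whose big hubs have, in total, more than $\sqrt m$ big neighbours. There are $O(n^{0.01}\sqrt m)=o(m)$ such hosts, and this rule keeps all skeleton degrees $o(m)$ during this stage.

A small hub is placed in $Q$ and has at most three embedded neighbours. Here we also forbid the home block, the blocks of those neighbours, and blocks for which the weight in (H3) has reached $n^{0.99}$. These blocks contain $O(m^2n^{0.01})=o(n)$ vertices.

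In both cases, at most a $2\sigma$ fraction of the block, or of $Q$, is forbidden. The average weight there is at most $\Omega$. So the chosen host has new weight at most $\Omega/(1-2\sigma)+\sigma n\le\Omega+6\sigma n$. ∎

### Placing the petals

Fix a good embedding of the hubs of at most $n$ trees. Let $P$ be a petal of $T$ without a big second hub. A *placement* of $P$ maps its vertices to vertices in distinct blocks. None of these blocks may be the home of $T$ or contain the host of a hub adjacent to $P$.

A placement uses the following *resources*:

* the petal $P$ itself;
* the *slot* $(T,x)$ for every $x$ in its image;
* the images of the edges of $P$, and of the edges from $P$ to its owner and second hub.

Given weights on placements, the *load* of a resource is the total weight of the placements using it.

**Lemma 9.** *Suppose that each placement $\phi$ of each petal $P$ has a weight $0\le\mu(\phi)=O(n^{-|P|})$, and that all loads are at most $1$. Take at most $n^2$ test sets, each of at most $3n$ resources. Then there is a family of placements of positive weight, no two sharing a resource, such that the number of resources used from each test set is within $4\xi n$ of its total load.*

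*Proof.* **Codegrees.** Fixing a petal and $i$ vertices of its image leaves total weight $O(n^{-i})$. There are at most $n^2$ petals in all and at most $n$ in one tree. At most $3n$ are attached to one given host, and by (H1) at most one is attached to two given hosts. In a given tree, at most one petal has its second hub at a given host.

It follows that the placements using two given resources have total weight $O(1/n)$, with one exception. If a hub of $T$ at $y$ owns $d$ petals, then the placements rooting these petals at $x$ all use $yx$ and $(T,x)$, and have total weight $O(d/n)$. We deal with the exceptions at big hubs by a preliminary random choice.

**Links.** A *link* is a pair $h=\{yx,(T,x)\}$, where $y$ is in the home block of $T$ and $x$ is not. A placement with a big owner has a link, formed by its owner edge and its root slot. Let $\nu(h)$ be the total weight of placements with link $h$, and put $\nu'(h)=(1-\xi)\nu(h)+n^{-0.06}$.

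For a resource $r$, let $\nu(r)$ and $\nu'(r)$ be the sums over links containing $r$. There are at most $2m$ such links, so $\nu'(r)=(1-\xi)\nu(r)+o(1)<1$.

Assign each edge and slot to a *cell*, which is an unordered pair of blocks. For $xy$ these are the blocks of $x$ and $y$. For $(T,x)$ they are the home of $T$ and the block of $x$. A cell has $O(m^2)$ resources, and each link lies within one cell. By (H2), the edges and slots of a placement lie in distinct cells, apart from the two in its link.

In each cell, $\nu'$ is a fractional matching in a bipartite graph between edges and slots. It is therefore a convex combination of matchings. Independently for each cell, choose a random matching of links with marginals $\nu'$.

A placement *survives* if its link, when it has one, is chosen, and none of its other resources is in a chosen link. Give each survivor $\phi$ the new weight $(1-\xi)\mu(\phi)/\mathbb P(\phi\text{ survives})$. This is $O(n^{0.06})\mu(\phi)$ if $\phi$ has a link, and $O(1)\mu(\phi)$ otherwise.

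**New loads.** Fix a resource $r$, and condition on the outcome in its cell if it has one. If $r$ lies in a chosen link $h$, its expected new load is $(1-\xi)\nu(h)/\nu'(h)\le1$. Otherwise it is at most $(1-\xi)(1-\nu(r))/(1-\nu'(r))\le1$.

Consider how much each other cell can change this load. Through placements with links, the effect of one cell is $O(m^2n^{-0.94})$, and the effects sum to $O(n^{0.06})$. Through other placements, the effect of one cell is $O(n^{-0.01})$ by (H3), and the effects sum to $O(1)$. So the squared effects sum to $O(n^{-0.01})$. Hence whp every new load is within $n^{-0.004}$ of its conditional expectation.

These conditional expectations lie in $[0,1]$, and each depends on at most one cell. So whp the new load of every test set is $1-\xi$ times the old one, up to $o(n)$. Fix an outcome with both properties.

**The matching.** Regard each survivor as the set of its resources, omitting the owner edge if it has a link. Survivors sharing such an edge also share the slot of that link, so the omission is harmless. Now all loads are at most $1+o(1)$, and all weighted codegrees are $O(n^{-0.01})$.

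Put $D=n^{10K}$. Replace each survivor of new weight $\mu'$ by $\lfloor D\mu'\rfloor$ copies, padded with new vertices to size $8K+3$. Apply Theorem B with $\Delta=(1+o(1))D$ and $a=1/(2000K)$, using the functions that count the resources a placement takes from each test set. To meet the lower bound on total weight, first add $\sqrt n\,\Delta$ isolated edges. Give them weight one in every test, and let them form one further test. This changes the counts by only $o(n)$. ∎

### Kernels

A *kernel* for $T$ is a function $f:[n]^2\to[0,O(1/n)]$ whose row sums $\operatorname{row}(x)$ and column sums $\operatorname{col}(x)$ are at most $1$, and whose total mass $s$ satisfies $\varepsilon n/4\le s\le v_T$.

Properly 2-colour each petal with the colours *row* and *column*. Map its root randomly according to the appropriate marginal of $f/s$. Map each child according to the conditional distribution given its parent. Then every edge of the petal has law $f/s$. Weight each map by $s/v_T$ times its probability.

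If a fraction $a$ of all petal vertices of $T$ are rows, these maps give the following loads.

* **(L1)** Each petal has load $s/v_T\le1$. The slot $(T,x)$ has load $a\operatorname{row}(x)+(1-a)\operatorname{col}(x)\le1$.
* **(L2)** Edges within petals put load $(e_T/v_T)(f(x,y)+f(y,x))$ on $xy$.
* **(L3)** A hub at $y$ owning $d$ petals puts load at most $(d/v_T)\max\{\operatorname{row}(x),\operatorname{col}(x)\}$ on $yx$. If all roots are rows, this load is $(d/v_T)\operatorname{row}(x)$.

By (H1), edges to second hubs add at most $12/(\varepsilon\sqrt K)$ to the load of any edge, summed over all trees.

To *clean* these weights, first discard maps that send a row or column to a vertex whose corresponding sum is below $K^{-2}$. Each remaining map of a petal $P$ has weight $O(n^{-|P|})$. Then discard maps that are not placements, and multiply all weights by $1-\xi$.

Every petal without a big second hub keeps at least a $1-2\xi$ fraction of its weight. If (L2) and (L3), summed over all trees, give every edge load at most $1+o(1)$, then Lemma 9 applies to the cleaned weights.

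## 6. The fractional packing

Let $Z$ be the set of vertices of $V$ with $F_0$-degree above $\rho n$, so $|Z|\le\rho n$. Choose disjoint sets $A,B_1\subseteq V\setminus(B_0\cup H\cup Z)$ with $|A|=\zeta n$ and $|B_1|=2k$. Put
$$B=B_0\cup H\cup Z\cup A\cup B_1,\qquad V'=V\setminus B.$$
Then $|B\setminus B_0|\le2\theta n$. Until Section 6.5 we treat the elements of $V'$ as abstract labels. They will then be assigned to the actual vertices at random.

### 6.1. Room for the hubs

**Boosters.** The principal hubs of a booster are $\partial C$ and the hubs of weight above $\theta n$. Give each a private host in the home block, if it has none yet. Declare all private hosts closed, including those of the early trees.

By (E3), a vertex of $H$ that is not private to an early tree has $F_0$-neighbours only in $B_0$ and among the early trees' private hosts. So Lemma 8, with $\sigma=\theta$ and $\Omega=\theta n$, embeds the booster hubs in $H$. Each non-private host carries weight at most $7\theta n$.

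For a booster $T=S_j$, put
$$\lambda_j=1-\frac{j}{8n},\qquad b_T=\lambda_je_T/v_T.$$
For $y\in H$, let $\alpha_y$ be the sum of $\lambda_jd/v_{S_j}$ over the booster hubs at $y$, where the hub belongs to $S_j$ and owns $d$ petals. Then $\alpha_y\le1$, and
$$\sum_{y\in H}\alpha_y+\sum_{j\ge k_0}b_{S_j}=\sum_{j\ge k_0}\lambda_j.\tag{4}$$

**Main trees.** Put $t_i=M-i\gamma n$. *Class $i$* consists of the main trees with order in $(t_i-\gamma n,t_i]$. The principal hubs of a main tree are its $1/\gamma$ heaviest. Its *type* records its class, $\lfloor p_T/(\gamma n)\rfloor$, and the weights of its principal hubs in decreasing order, rounded down to multiples of $\gamma^2n$.

Split each type into *clusters* of a common size $(1+o(1))\tau n$ divisible by $m$, adding duplicate trees where necessary. The number of types is bounded in terms of $\gamma$, so fewer than $\gamma n$ duplicates are needed. We treat them as main trees.

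Give each cluster its own set of hosts in $V'$, as many as it has trees. Split these into blocks, each the home of $m$ of its trees. At least $\varepsilon n/2$ vertices of $V'$ are left over; let $B^*$ be a set of that many. Partition all vertices not yet in blocks arbitrarily into blocks.

For a cluster in class $i$, let $p^*$ be its largest value of $p_T$. For its hosts $y$ and trees $T$, put
$$\alpha_y=\frac{p^*+13\gamma n}{t_i+\zeta n},\qquad b_T=\frac{e_T}{t_i+\zeta n}.$$
Since $p_T+e_T\le t_i$, we have $\alpha_y+b_T\le1-\zeta/4$.

### 6.2. The line

Replace every vertex by $q=n$ *clones*. For each $y$ in $H$ or in a cluster, call $\lceil\alpha_yq\rceil$ of its clones *star clones*. Omit the star clones of $H$ and all clones of $A\cup Z$. Arrange the other clones on a line, starting at $0$ with spacing $1/q$, in this order:

1. the remaining clones of $B$, with those of $B_1$ last;
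2. the non-star clones of $V'\setminus B^*$;
3. the clones of $B^*$;
4. the star clones of the clusters, with classes of larger trees higher;
5. the clones of $W$, in the order of $W$.

Let $\Lambda$ be the total length of parts 1–4.

List the boosters in order, followed by the main trees in order of class. Let $L_T$ be $k_0+1$ plus the sum of $b_{T'}$ over all trees $T'$ listed before $T$. The *window* of $T$ is the set of multiples of $1/q$ in $[L_T,L_T+\tau n)$. Note that $L_{S_j}\le j+1$.

Let $L^*$ be the value of this running sum after the boosters, and let $L_i$ be its value after class $i$. By (4),
$$\Lambda-L^*\ge M+\sum_{j=k_0}^{k-1}\frac j{8n}-(\zeta+\rho)n-2\ge M+\frac{\delta^2n}{20}.$$
This is the room created by the boosters.

Let $z_i$ be the position where the star clones of class $i$ begin. Classes $0,\dots,i$ have at most $M-t_i+2\gamma n$ trees, and equally many hosts. Since $\alpha_y+b_T\le1-\zeta/4$, we obtain
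$$c_i:=z_i-L_i-\tau n\ge t_i+\zeta n.\tag{5}$$

A *clone matching* is a set of ordered pairs (row, column) of clones, in which each clone occurs at most once as a row and at most once as a column. Its *projection* assigns to $(x,y)$ the number of its pairs lying over $(x,y)$, divided by $q$. A projection has row and column sums at most $1$.

### 6.3. The kernels

**Boosters.** For each multiple $\ell$ of $1/q$ in $[k_0+1,L^*+\tau n)$, in increasing order, we define a clone matching $\mathcal M_\ell$. Its columns are all the clones of $V'\cup W$. A clone of $V'$ at position $z$ gets the row at position $z-\ell$, which is a clone of $B_1\cup V'$.

Next process the clones of $W$ upwards. Below the current clone, exactly $\ell q$ clones of $V'\cup W$ are not yet rows. Among these:

* at most $k_0q$ lie over $F_0$-neighbours in $W$ of the current vertex, by (E1);
* fewer than $q$ lie over the current vertex;
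* at most $(\ell-k_0-1)q$ were the current clone's row in an earlier matching.

So we can choose a row of none of these kinds. The matchings $\mathcal M_\ell$ are pairwise disjoint.

Let $W_j'=\{w:g(w)>\max(j,k_0+\tau n)\}$. For each $\ell$ in the window of $S_j$, restrict $\mathcal M_\ell$ to the columns over $V'\cup W_j'$. The kernel of $S_j$ is $\lambda_j$ times the average of the projections. Colour each petal so that at most half of its vertices are rows.

**Main trees.** Let $T$ be in class $i$. For each $\ell$ in its window, take the clone matching $\{(x,x+\ell):0\le x<c_i\}$.

We modify this matching to avoid pairs inside $B$. Such pairs occur only if $\ell<2\beta n$. Let $z^*$ be the position where $B^*$ begins, and choose a multiple $s$ of $1/q$ uniformly from $[z^*,z^*+\varepsilon n/8)$. For every pair $(x,x+\ell)$ inside $B$, make the replacement
$$(x,x+\ell),\ (x+s,x+s+\ell)\quad\longrightarrow\quad(x,x+s+\ell),\ (x+s,x+\ell).$$
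The second pair on the left is in the matching. Indeed, here $L_i\le\ell+2\gamma n$, so $c_i\ge z^*+\varepsilon n/2-3\beta n$. The new pairs join $B$ to $B^*$, and the sets of rows and columns are unchanged.

The kernel of $T$ is $v_T/c_i$ times the projection, averaged over $\ell$ and $s$. Colour all petal roots as rows.

### 6.4. Edge loads

We check that (L2) and (L3) give each edge load at most $1+o(1)$. We charge these loads to unordered pairs of clones, so that the load of an edge is at most the average charge of its $q^2$ pairs. There are four kinds of charge.

**(a) Unmodified matching pairs.** A tree $T$ charges at most $b_T/(\tau n)$ to each such pair in its matchings. A pair belongs to only one value of $\ell$. The values $b_T$ of the trees whose windows contain $\ell$ sum to at most $\tau n+1$. So the charge is at most $1+o(1)$.

**(b) Owner edges of boosters.** These go from $y\in H$ to vertices outside $H$, and have load at most $\alpha_y$. Charge them to the pairs containing a star clone of $y$. These clones are not on the line.

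**(c) Owner edges of main trees.** We will ensure that each host $y$ of a cluster in class $i$ owns at most $p^*+13\gamma n$ petals. By (5) this is at most $\alpha_yc_i$. So it suffices to charge $1$ to each pair formed by a star clone of $y$ and a clone below $c_i$.

Such a pair has length greater than $L_i+\tau n$, so it is not charged in (a) by boosters or by classes up to $i$. The matchings of later classes lie entirely below $z_i$. Pairs charged for different hosts have different upper clones.

**(d) Modified pairs.** By (5) for the last class, pairs between $B$ and $B^*$ are longer than every $\ell$ in any window. They contain no star clone, so they receive no other charge. Averaging over $s$, a tree charges at most $16b_T/(\varepsilon n)$ to each. Only trees with $L_T<2\beta n$ contribute, so the total is at most $16(2\beta n+1)/(\varepsilon n)<1$.

### 6.5. Avoiding the used edges

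Now assign the labels of $V'$ to its vertices by a uniformly random bijection. Whp the following hold.

* Each vertex of $V'$ has at most $3\rho m$ $F_0$-neighbours in each block of a cluster.
* Each kernel has mass at most $4\rho n$ on edges of $F_0$.

For the second claim, pairs inside $W$ avoid $F_0$ by construction. Every other pair in a kernel has one end in $V'$, and its other end has at most $\rho n$ $F_0$-neighbours in $V'$. So it lies in $F_0$ with probability at most $3\rho$. A transposition changes the mass by at most $4$, which gives concentration.

**Hubs of main trees.** By Theorem A, identify each block of a cluster with $\mathbb Z_m$ so that no $F_0$-edge has difference $2^a-2^{a'}$ with $1\le a,a'\le1/\gamma$. Put the $a$-th heaviest hub of the block's $s$-th tree at $s+2^a$.

The nonzero differences $2^a-2^{a'}$ are distinct, so no edge is used twice. Each host receives one hub of each rank, and hence weight at most $p^*+2\gamma n$. Apply Lemma 8 to each cluster, with $\sigma=2\gamma$ and $\Omega=p^*+\gamma n$. Every host ends with weight at most $p^*+13\gamma n$, as required in (c).

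Call a pair *bad* if it is a loop, an edge of $F_0$, or a skeleton edge. By (H1), the mass of any kernel on skeleton edges and loops is much smaller than $\rho n$.

**Repairing main kernels.** Delete bad pairs and pairs meeting a host of the tree's own hubs. This removes mass at most $5\rho n$. After cleaning, also discard placements whose edge to the owner or second hub is bad.

A vertex of $V'$ lies in at most $2\rho n$ bad pairs, and $v_T\ge\varepsilon n/2$. So every petal without a big second hub keeps load at least $1-20\rho/\varepsilon$.

**Repairing booster kernels.** Remove the mass of each bad pair $(x,y)$. Spread that amount evenly over the non-bad pairs $(x,a)$ with $a\in A$. Spread the same amount evenly over the non-bad pairs $(a,y)$ with $a\in A$.

Row and column sums outside $A$ are unchanged, and those in $A$ are at most $10\rho/\zeta$. The total mass is at most
$$|V'\cup W_j|+5\rho n\le|S_j|+j-\beta n+5\rho n\le v_{S_j},$$
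so we do have a kernel.

Each vertex lies in at most $(\rho+\xi)n$ bad pairs of positive mass. Hence, for $x\notin A\cup H$, the new loads on the edges from $x$ to $A$ sum to at most $2\rho n$, and each is at most $4\rho/\zeta$. These edges carry no other load. Edges from $H$ to $A$ are covered by (b). No edge from a booster hub to $A\cup B_1\cup V'\cup W$ is bad. Clean these weights as well.

### 6.6. Rounding

Apply Lemma 9 with the following test sets: all slots of each tree; its slots outside $B$; the petals owned at each host; the down-edges of each $w\in W$; and the edges from each $x\in V'$ to $A$. We obtain edge-disjoint partial embeddings that avoid $F_0$ and have the following properties.

**(P1)** *A booster $S_j$ covers all but at most $j$ vertices of $V'\cup W_j$. Elsewhere it uses only its hub hosts and vertices of $A\cup B_1$.*

Each restricted matching covers all clones of $V'\cup W_j'$ as columns, and all but $\ell q$ of them as rows. So by (3) and (L1), the number of uncovered vertices is at most
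$$\frac{2\tau n}\kappa+\frac j8+\frac{j+1+\tau n}2+7\xi n\le j.$$

**(P2)** *Boosters use at most $\max\{0,g(w)-k_0\}$ down-edges of each $w\in W$.*

If $g(w)\le k_0+\tau n$, they use none. Otherwise, each of the $g(w)-k_0$ relevant boosters puts total load at most $\lambda_j+3/K\le1-\kappa/9$ on these edges. This follows from (L2), (L3) and $p_T+e_T=v_T$, because a pair with row $w$ always has a higher column. The saving is at least $\tau\kappa n/9$, which exceeds the error $4\xi n$.

**(P3)** *Main trees use no edge inside $B$ and no vertex of $A\cup W$. Each has at most $\sqrt\rho\,n$ unembedded vertices. At most $\sqrt\rho\,n$ of their unembedded petals are attached to any one host.*

This follows from the lower bound on petal loads, together with (H1) for petals that have a second hub.

**(P4)** *At most $4\rho n$ edges from any $x\in V'$ to $A$ are used. The only used edges inside $A$ are those of $F_0$.*

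## 7. Completing the packing

### Boosters

We complete the boosters in order, inside $B$. By (2) and (P1), at most $|B|$ vertices of $S_j$ are not embedded outside $B$.

Let $B'$ be the set of vertices of $B_0$ lying on at most $\theta n$ used edges inside $B$. At most $kn$ edges inside $B$ are used, so (A3) holds with $U=B$. In this stage, all new non-items outside $R$ will go into $B'$.

Condition (A1) holds by construction. In particular, booster petals avoid $H$, and booster hubs avoid the private hosts of other trees. For (A2), the partial embeddings of Section 6 use no edge from $B$ to $B_0$. There are three cases.

* If $x$ is a private host, disregard its own tree if that tree is complete. Other trees use at most $2k$ edges from $x$ to $B_0$.
* If $x\in H$ is not private, at most $7\theta n+2k$ edges from $x$ to $B_0$ are ever used.
* If $x\notin H$, disregard the last tree that put a non-item on $x$ in Section 4 or in this stage. At most $\theta n+2k$ used edges to $B_0$ remain.

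So Lemma 5 embeds $R\cup C^\circ$; fix an outcome satisfying its conclusion. Next embed $J$ and the missing petals greedily into $B'$, top-down.

Throughout, at least $|I|\ge\eta^4n$ vertices of $B$ are unused by $S_j$, and $|B\setminus B'|\le3\theta n$. Each new vertex has at most two embedded neighbours, whose hosts each lie on at most $11\theta n$ blocked edges inside $B$. So a choice always exists. Finally, Lemma 5 embeds the items.

This stage uses only edges inside $B$, and none inside $A$.

### Main trees

Embed their missing petals greedily into $A$, top-down. For each vertex, choose a host that is unused by its tree, lies on at most $\zeta n/10$ used edges inside $A$, and is joined by unused edges to the hosts of its at most two embedded neighbours.

By (P3) and (P4), at most $2\sqrt\rho\,n^2$ edges inside $A$ are ever used. So the first two conditions exclude at most $(\sqrt\rho+40\sqrt\rho/\zeta)n$ vertices. A neighbour in $A$ excludes at most $\zeta n/10+4K$ more, and a hub excludes at most $2\sqrt\rho\,n$. Since $|A|=\zeta n$, a choice always exists.

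### Near-stars

Give each $w\in W$ its unused down-edges and its gifts. These edge sets are pairwise disjoint. By (E2) and (P2), the set given to $w$ has at least $w-1-g(w)=|T|-1$ edges, where $T$ is the near-star of $w$. By (E1), (P1) and (P3), it includes all but at most $2k_0$ of the edges from $w$ to $B_0$.

Take the near-stars in turn. Put a vertex $v$ of maximum degree of $T$ at $w$. As $T$ is not far, the components of $T-v$ with at least two vertices have at most $2\eta n$ vertices in total. Embed them greedily into $B_0$, top-down from $v$, choosing hosts that lie on at most $\beta n/10$ edges inside $B_0$ used by other trees.

At most $(\delta+\eta)n^2$ edges inside $B_0$ are ever used, so this rule excludes at most $40\eta n/\beta$ vertices. The parent's host excludes at most $\beta n/10$ more, and $T$ itself occupies at most $2\eta n$. So a choice always exists.

The remaining vertices of $T$ are leaves adjacent to $v$. Since $w$ was given at least $|T|-1$ edges, enough of them lead to vertices not yet used by $T$. Put the leaves there.

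After discarding the duplicates, we have packed all the trees $T_t$ with $\varepsilon n\le t\le n$ into $K_n$. This proves Theorem 3, and hence Theorems 1 and 2. ∎

## References

1. P. Allen, J. Böttcher, D. Clemens, J. Hladký, D. Piguet, A. Taraz, *The tree packing conjecture for trees of almost linear maximum degree*, preprint, 2021.
2. J. Balogh, C. Palmer, *On the tree packing conjecture*, SIAM J. Discrete Math. 27 (2013).
3. B. Bollobás, *Some remarks on packing trees*, Discrete Math. 46 (1983), 203–204.
4. J. Böttcher, J. Hladký, D. Piguet, A. Taraz, *An approximate version of the tree packing conjecture*, Israel J. Math. 211 (2016), 391–446.
5. P. Chalise, A. Clark, E. K. Gnang, *A proof of the tree packing conjecture*, arXiv:2410.13840.
6. M. Cisiński, *Online packing of the three largest trees*, arXiv:2611.04674.
7. S. Ehard, S. Glock, F. Joos, *Pseudorandom hypergraph matchings*, Combin. Probab. Comput. 29 (2020); arXiv:1907.09946.
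8. A. Ferber, W. Samotij, *Packing trees of unbounded degrees in random graphs*, J. London Math. Soc. 99 (2019).
9. A. Gyárfás, J. Lehel, *Packing trees of different order into $K_n$*, in Combinatorics (Keszthely, 1976), North-Holland, 1978.
10. F. Havet, B. Reed, M. Stein, D. R. Wood, *A variant of the Erdős–Sós conjecture*, J. Graph Theory 94 (2020).
11. A. M. Hobbs, B. A. Bourgeois, J. Kasiraj, *Packing trees in complete graphs*, Discrete Math. 67 (1987).
12. B. Janzer, R. Montgomery, *Packing the largest trees in the tree packing conjecture*, J. Eur. Math. Soc. (2026), doi:10.4171/JEMS/1794; arXiv:2403.10515.
13. F. Joos, J. Kim, D. Kühn, D. Osthus, *Optimal packings of bounded degree trees*, J. Eur. Math. Soc. 21 (2019).
14. O. Riordan, A. Scott, *A short proof of the Erdős–Sós conjecture*, arXiv:2609.15893.
15. N. Sauer, J. Spencer, *Edge disjoint placement of graphs*, J. Combin. Theory Ser. B 25 (1978).
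16. A. Żak, *Packing large trees of consecutive orders*, arXiv:1510.07467.
17. S. Zaks, C. L. Liu, *Decomposition of graphs into trees*, Proc. Eighth Southeastern Conference on Combinatorics, Graph Theory and Computing, 1977.
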